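\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\ep{\varepsilon}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cD{\mathcal D}

\begin{document}
\title{Decomposition of balls in every dimension $d\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $d\ge2$ the $d$ dimensional ball, open or closed, can be partitioned into finitely many, and at least two, congruent sets. This is new for the disk and for $d=5$. If $d\ge5$, then a partition into $m\ge2$ pieces exists if and only if $m\ge d+1$. If $d=3$ or $4$, then it exists for every $m\ge6$.
\end{abstract}

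\section{Introduction}

In 1949 van der Waerden \cite{vdW} asked for a proof that a disk is not the disjoint union of two congruent sets. Call a set {\bf $m$-divisible} if it is the union of $m$ pairwise disjoint and pairwise congruent sets. Let $B_d$ be the unit ball of $\rr^d$, open or closed, and let $\tau(B_d)$ be the least $m\ge2$ for which $B_d$ is $m$-divisible.

Wagon \cite{W} showed that $B_d$ is not $m$-divisible for $2\le m\le d$. The obstacle is the centre. By the Lusternik--Schnirelmann theorem the closure of some piece would contain two antipodal points of the sphere. Then all the congruences would fix the centre, which would belong to every piece.

Richter \cite{R} proved that a typical convex body is not $m$-divisible for any $m\ge2$. Balls behave differently. Kiss and Laczkovich \cite{KL} decomposed $B_d$ when $3\mid d$, and $B_3$ into any number $m\ge22$ of pieces. Kiss and Somlai \cite{KS} decomposed $B_d$ for $d=4$ and $d\ge6$. They used $4d+6$ pieces for even $d\ne6$, and obtained $\tau(B_d)<20d$ for $d\ge10$. As far as we know, these are the best published results. They leave open the value of $\tau(B_d)$ and the dimensions $5$ and $2$. We show that Wagon's bound is the truth from dimension five on.

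\begin{theorem}\label{t1}
Let $d\ge3$ and $m\ge6$. Then $B_d$ is $m$-divisible if and only if $m\ge d+1$. In particular, $\tau(B_d)=d+1$ for every $d\ge5$.
\end{theorem}

The constructions of \cite{KL,KS} need free groups of isometries, which do not exist in the plane. Nevertheless the disk can be decomposed.

\begin{theorem}\label{t2}
The disk $B_2$ is $m$-divisible for infinitely many $m$.
\end{theorem}

Thus $B_d$ is divisible for every $d\ge2$. For $d\ge3$ only the pairs $(d,m)=(3,4)$, $(3,5)$, $(4,5)$ remain undecided. Both proofs use the axiom of choice.

For Theorem \ref{t1} we keep the framework of \cite{KL,KS}: we take generic isometries, only one of which moves the origin, and study the graph they generate. There, every point but one had to be coverable in three ways. We allow points with one or two options, and keep them under control by Gale's arrangement of hemispheres \cite{G}.

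For Theorem \ref{t2} we take a piece that is centrally symmetric apart from a countable set. Turning over some of its copies frees exactly enough to cover the centre. Turning over symmetric parts is familiar from the tilings in \cite{HW}, where the pieces may share boundary points. The rest of the disk is tiled by the method of absorption and regularity boosting from design theory \cite{Ke,GKLO,DP2}. The product trick of Lemma \ref{spread} is in the spirit of these papers and of \cite{GLT}.

Section \ref{not} fixes the notation. Section \ref{graph} contains a lemma on infinite graphs, and Section \ref{cyc} describes the cycles of our graph. In Section \ref{high} we prove Theorem \ref{t1}. Sections \ref{centre} and \ref{rest} are independent of these three and prove Theorem \ref{t2}. Section \ref{prob} lists the remaining problems.

\section{Notation}\label{not}

A \emph{walk} in a graph never returns at once along the edge it has just used. Two parallel edges form a cycle.

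\emph{Generic} means outside countably many proper algebraic subsets. Our real parameter spaces are Zariski dense in their irreducible complexifications. So if a homogeneous linear system depends polynomially on the parameters and has only the zero solution for one complex choice of them, then the same holds for generic real parameters.

We identify the plane with $\cc$, and sets with their indicator functions. We write $[x]$ for the indicator of $\{x\}$, and $*$ for convolution. For a function $f$, its images under $y\mapsto y+x$ and $y\mapsto\gamma y$ are $T_xf$ and $\gamma f$. The group of $n$th roots of unity is $C_n$. For a finite group $G$ of rotations, $G\cdot f=\sum_{\gamma\in G}\gamma f$.

We use the inequalities of Chernoff and McDiarmid, and the Lov\'asz local lemma in the following form. Let each bad event depend on finitely many independent, finitely valued variables. If, for each bad event, the probabilities of the bad events sharing a variable with it add up to at most $1/8$, then all of them can be avoided. By compactness this holds for infinite families too.

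\section{A lemma on infinite graphs}\label{graph}

Let $R_1,\dots,R_m\in O(d)$ and $0<|b|<1$. Put
\[ g_i(y)=R_iy\quad(i<m),\qquad g_m(y)=R_m(y+b). \]
A \emph{core} is a vector $y\ne0$ with $y,y+b\in B_d$. Let $\cG$ be the bipartite graph whose two classes are the cores and the \emph{points} of $B_d$, and in which an edge labelled $i$ joins $y$ to $g_i(y)$. If $A$ is a set of cores to which every point sends exactly one edge, then the sets $g_i(A)$ partition $B_d$.

\begin{lemma}\label{match}
Suppose that no point is isolated, that every component of $\cG$ has at most one cycle, and that the following hold for some $L\ge2$.
\begin{enumerate}[(i)]
\item Every walk of length $L$ has an inner point of degree at least $3$.
\item If a walk $x_0,y_1,x_1,y_2,x_2,\dots$ starts at a point of degree $1$, and its points $x_2,x_4,\dots$ all have degree $2$, then it is shorter than $L$.
\item No walk of length between $1$ and $10L$ has points of degree $1$ at both ends.
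\end{enumerate}
Then $B_d$ is $m$-divisible.
\end{lemma}

\begin{proof}
By (iii), the balls of radius $3L$ around the points of degree $1$ are disjoint trees. On every walk as in (ii), select the cores $y_j$ with $j$ odd and discard those with $j$ even. Remove these cores, and also the neighbours of the selected ones. Each removed point is covered exactly once, and the remaining cores keep all their edges. A remaining point loses at most one edge. If it does, then it had degree at least $3$ and lies within distance $L+1$ of a point of degree $1$. So all remaining points have degree at least $2$.

A remaining cycle, traversed repeatedly if necessary, contains a walk of length $L$ outside the balls of radius $L+1$. By (i), it has a point that still has degree at least $3$. If the cycle has an even number of points, select every second core on it. Otherwise cover that point by a core off the cycle, and the other points by every second core on the cycle. In a component without a cycle, fix a root. Now move outwards from the cycle or the root, and let each uncovered point select a neighbour farther out.
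\end{proof}

\section{Cycles of generic isometries}\label{cyc}

The next statement is the form we need of the conjecture that closes \cite{KS}. Results of this kind were proved in \cite{KL} for $d=3$ and in \cite{KS} for even $d\ne6$. The use of representations of $SL_2$ follows Borel \cite{B}.

\begin{proposition}\label{cycles}
Let $d\ge3$ and $m\ge4$, and fix signs $\sigma_i$, all equal to $1$ unless $d=5$. For generic $R_i\in\sigma_iSO(d)$ and a generic direction of $b$, whatever $|b|$ is, every component of $\cG$ has at most one cycle, and the component of the point $0$ has none.
\end{proposition}

\begin{proof}
If the first assertion fails, then $\cG$ has a finite connected subgraph $\Delta$ with minimum degree at least $2$ and more edges than vertices. If the second fails, we get such a $\Delta$, with an edge labelled $m$, after adjoining $0$ as a core with its $m-1$ edges to the point $0$. Regard the vertices as unknowns satisfying $x=g_i(y)$ along the edges. Replace $b$ by $sb$, where $s$ is a further unknown, put equal to $0$ if the label $m$ does not occur. This homogeneous system has a nonzero solution. There are countably many labelled graphs $\Delta$. So it suffices to find, for each, complex parameters for which there is only the zero solution.

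Let $V_k$ be the space of binary forms of degree $k$. The group $SL_2(\cc)$ acts by special orthogonal maps on $V_2$, $V_4$ and $V_1\oplus V_1$, and $\cc^d$ is a sum of such modules. Placing $b$ in one summand, we see that it is enough to treat the system
\[ x=\sigma_ih_iy\quad(i<m),\qquad x=\sigma_mh_my+sb \]
in $V_k$, where $k\in\{1,2,4\}$ and $h_i\in SL_2$. Negative signs occur only for $k=4$.

Let $h_1=1$, and let $h_2,\dots,h_{m-1}$ freely generate a Schottky group $H\subset SL_2(\rr)$. Its nontrivial elements are hyperbolic, and noncommuting elements have no common fixed point on the projective line. A nonzero form fixed up to sign by a hyperbolic element is a multiple of a power of the quadratic form vanishing at its two fixed points. Hence no nonzero form is fixed, up to sign, by two noncommuting elements. This settles the case when the label $m$ does not occur. From now on we assume that it does.

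\emph{The case $k=2$.} Let $h_2,\dots,h_m$ be Schottky generators, which is an open condition. As above, $s=0$ gives only the zero solution. Some closed walk of $\Delta$ gives a cyclically reduced word $w$ containing $h_m$. Identify $V_2$ with $\mathfrak{sl}_2$. The translation part of the affine map belonging to $w$ is $\dot ww^{-1}$, where $h_m$ moves along $\exp(tb)h_m$. If this map fixes $x$, then $\dot ww^{-1}=x-wxw^{-1}$, so $\operatorname{tr}\dot w=0$. If this happened for all choices, then $\operatorname{tr}w$ would not depend on $h_m$. But for
\begin{equation}\label{hm}
h_m=u\operatorname{diag}(t,t^{-1})v^{-1}
\end{equation}
with generic $u,v$, the degree of $\operatorname{tr}w$ in $t$ is the number of letters $h_m^{\pm1}$ in $w$.

\emph{The cases $k=1,4$.} Use \eqref{hm} with generic real $u,v$. In the monomial coordinates of $u^{-1}x$ and $v^{-1}y$, an edge labelled $m$ says that $x_j=\pm t^{k-2j}y_j+sb_j$. For $j<k/2$, multiply $b_j$ by $t^{k-2j}$ and divide the equation by the same number. Take $b_{k/2}=0$ if $k=4$, and let $t\to\infty$. It suffices to show that the limit system has only the zero solution.

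Put $r=\lceil k/2\rceil$. In the limit, the edge prescribes the first $r$ Taylor coefficients of $x$ at a generic real point $P^+$, and those of $y$ at another one, $P^-$. The prescribed values are $sJ^+$ and $sJ^-$, where $J^\pm$ are at our disposal. For $k=4$ the edge also says that $x_2=\pm y_2$.

Delete the edges labelled $m$. In each resulting component, all unknowns are images of one form $f$ under $\pm H$. Each end of a deleted edge imposes a condition on $f$ at a point $hP^\pm$ with $h\in H$. Since $\Delta$ has more edges than vertices, some component has a cycle or at least three such ends. There we get conditions at three distinct points. The components without this property are paths with two ends.

Let $s=0$. A form with three zeros of order $r$ vanishes. A path next to a vanishing component has two zeros, of orders adding up to $k+1$, so it vanishes too. Thus the solution is zero.

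Let $s=1$. We choose $J^\pm$ to make the three conditions inconsistent. Suppose that two are of one type and the third is of the other. Prescribe zero for the two. This leaves a space of dimension $k+1-2r<r$, so some value of the third is not attained.

Otherwise the points are represented by vectors $P_i=\gamma_iP$, with distinct $\gamma_1,\gamma_2,\gamma_3\in H$ and generic $P\in\rr^2$. We may assume $\gamma_3=1$. For $k=1$, prescribe $f(P_i)=1$. Then $(\gamma_1-1)P$ and $(\gamma_2-1)P$ are parallel for generic $P$, so $\gamma_1-1=c(\gamma_2-1)$. Taking the determinant of $\gamma_1$ gives $(c-c^2)(\operatorname{tr}\gamma_2-2)=0$, which is impossible.

For $k=4$, prescribe that $f(X)=\det(P_i,X)f_i(X)$ with $f_i(P_i)=\pm1$. Then $f$ is the product of these three determinants and a linear form. Apply the linear form to the relation $\alpha_1P_1+\alpha_2P_2+\alpha_3P_3=0$, where $\alpha_1=\det(P_2,P_3)$ and so on cyclically. We get $\pm\alpha_1^2\pm\alpha_2^2\pm\alpha_3^2=0$. The $\alpha_i$ are indefinite quadratic forms in $P$, so we have an identity, say $\alpha_1^2=\alpha_2^2+\alpha_3^2$. The real zeros of $\alpha_1$ are then zeros of $\alpha_2$ and $\alpha_3$, so $\gamma_1,\gamma_2$ have the same axis. Hence the $\alpha_i$ are, up to sign, proportional to $\sinh(a+c)$, $\sinh a$, $\sinh c$ with $ac\ne0$. But
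\[ \sinh^2(a+c)-\sinh^2a-\sinh^2c=2\sinh a\,\sinh c\,\cosh(a+c)\ne0.\qedhere \]
\end{proof}

\section{Construction of the congruent pieces for $d\ge3$}\label{high}

Throughout this section $d\ge3$ and $m\ge\max(6,d+1)$.

\subsection{A degenerate system of hemispheres}

We define unit vectors $\bar a_1,\dots,\bar a_m$ and a subspace $W$.

If $d\ge6$, let $\bar a_i$ have the direction of $(-1)^i(1,i,\dots,i^{d-5},0,0,0,0)$. Let $Z$ and $W$ be spanned by the last four and the last two coordinate vectors.

If $d\le5$, the first six vectors form three \emph{pairs}, $\bar a_{2j}=-\bar a_{2j-1}$. We require only that $\bar a_1,\bar a_3,\bar a_5$ be independent, and $W$ is their orthogonal complement.

\begin{lemma}\label{gale}
For every $\eta>0$ there are unit vectors $a_i$ with $|a_i-\bar a_i|<\eta$ and the following property. For a unit vector $x$, count the indices with $\langle x,a_i\rangle>0$, only among $i\le6$ if $d\le5$. The count is at least $1$. It is at least $2$ if $\operatorname{dist}(x,W)\ge\eta$. It is at least $3$ if $d\ge6$ and $\operatorname{dist}(x,Z)\ge\eta$.
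\end{lemma}

\begin{proof}
By Gale's lemma \cite{G}, if $t_1<\dots<t_n$ and $p\ne0$ is a real polynomial, then $(-1)^ip(t_i)>0$ for at least $\lfloor(n-\deg p)/2\rfloor$ indices. For $d\ge6$, normalize the vectors
\[ (-1)^i(1,i,\dots,i^{d-5},\ep i^{d-4},\ep i^{d-3},\ep^2i^{d-2},\ep^2i^{d-1}). \]
For small $\ep$, the polynomial given by $x$ is relatively close to one of degree at most $d-5$ when $x$ is away from $Z$, and to one of degree at most $d-3$ when $x$ is away from $W$. The claim follows by compactness.

For $d\le5$, use the first $d$ coordinates of $(-1)^i(1,t_i,t_i^2,\ep t_i^3,\ep t_i^4)$ for $i\le6$. First take $t_{2j-1}<t_{2j}$ close to $j$, and then take $\ep$ small. A fixed linear map carries the limit directions to the given ones.
\end{proof}

Let $\sigma_i=-1$ if $d=5$ and $i\in\{2,4,6\}\setminus\{m\}$, and let $\sigma_i=1$ otherwise. Fix a unit vector $e$. Consider all systems $\bar R_i\in\sigma_iSO(d)$ with
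\[ \bar R_ie=\bar a_i\quad(i<m),\qquad \bar R_me=-\bar a_m, \]
where for $d\le5$ the $\bar a_i$ vary too, subject to the pairing. This is an irreducible parameter space.

A \emph{linear walk} is a sequence of nonzero vectors, alternately called points and cores, with $x=\bar R_iy$ along each edge and with different labels on consecutive edges. For $d\ge6$, an inner point is \emph{critical} if it lies in $Z$. For $d\le5$, it is critical if its two labels belong to two different pairs and it is orthogonal to the third pair.

\begin{lemma}\label{walks}
For generic $\bar R_i$, every linear walk has these properties.
\begin{enumerate}[(1)]
\item At most one of its points, counted by position, lies in $W$.
\item If it starts with a point of $W$, then at most one point is critical.
\item No five consecutive points are critical.
\end{enumerate}
\end{lemma}

\begin{proof}
For each property it suffices to find one choice of parameters over the field $\cc(t)$. We take $\bar R_i=\pm u_iDv_i^{-1}$ with $u_i,v_i\in SO(d,\cc)$. Here $D\in SO(d,\cc(t))$ is diagonalizable over $\cc$, with eigenvalues $t^\rho$. The \emph{weights} $\rho$ are $\pm1,\dots,\pm r$, once each, and $0$ with multiplicity $d-2r$. Each end of an edge carries an isotropic flag $E_1\subset\dots\subset E_r$, formed by the directions that are contracted when the edge is crossed from that end. Two flags are \emph{opposite} if $E_j$ and $E'_j$ pair nondegenerately for all $j$.

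The \emph{slope} of an edge is the increase along it of the degree in $t$ of the vector. It is an integer in $[-r,r]$. If we leave a vertex with slope $\rho'$, its leading coefficient has no component of weight above $\rho'$. The reverse statement holds on arrival. Suppose that the two flags at a vertex are opposite, so that they define a common weight decomposition. If we arrive with slope $\rho$ and leave with slope $\rho'$, then the leading coefficient has only weights in $[\rho,\rho']$. Thus slopes never decrease, and where the slope stays the same, the leading coefficient lies in a single weight space.

First let $d\ge4$, with $r=1$ if $d=4$ and $r=2$ otherwise. Keep the vectors $c_i=\sigma_i\bar R_ie$ fixed and real; if $d\le5$, take $c_i=c_1$ for $i>6$. Let $u_i,v_i$ be generic subject to sending a fixed unit vector of weight zero to $c_i$ and to $e$, respectively. The flags are then generic in $e^\perp$ at cores, and in $c_i^\perp$ at points.

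They are opposite, as one example shows. Take orthonormal vectors $f_1,\dots,f_{2r}\in c_i^\perp$, with $f_2,\dots,f_{2r}$ orthogonal to $c_j$, and the flag spanned by the $f_{2l-1}+\sqrt{-1}f_{2l}$. Move the conjugate flag by the plane rotation taking $c_i$ to $c_j$. The two flags are opposite unless $c_j=-c_i$. In that case use the conjugate flag itself. This is allowed for $d\ne5$, where the flags of $c_j^\perp$ form one orbit. For $d=5$ our choice of signs excludes the case. The same example works at cores.

We have $W\subset c_i^\perp$ and $\dim W\le r$, so generically $W\cap E_r^\perp=0$. Hence a walk leaves $W$ with positive slope and arrives in $W$ with negative slope. This proves (1).

The spaces of nonzero weight at a point are the lines $E_1$ and $E_2\cap(E_1')^\perp$, and the same with the flags interchanged. The critical subspace does not contain $c_i^\perp$, so generically it contains none of these lines. (The second line moves in $E_2$ when $E_1'$ moves.) So a critical point cannot preserve a nonzero slope, which proves (2). If $d\ge6$, then the space $(E_2+E_2')^\perp$ of weight zero generically meets $Z$ trivially, as we see by taking both flags inside $Z$. So every critical point increases the slope, and (3) follows. For $d=3$, (1) and (2) are void.

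It remains to prove (3) for $d\le5$. Let $r=\lfloor d/2\rfloor$, so that all weight spaces are lines. Let $u_i,v_i$ be fully generic for $i=1,3,5$, and put $\bar R_{i+1}=\sigma_{i+1}\bar R_iS_i$. Here $S_i$ is $-1$ on a real plane $U$ and $1$ on $U^\perp$, and we take $e\in U$ or $e\perp U$ as the pairing requires. Flags from different pairs are generic, hence opposite. At a core, the flags from one pair are $E$ and $S_iE$. They are opposite too, because $\langle S_ix,y\rangle=-2\langle x_U,y_U\rangle$ on an isotropic space. At a critical point the labels come from different pairs. The leading coefficient of the direction of the third pair is an independent generic isotropic vector, so it is orthogonal to no weight line. Again every critical point increases the slope.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

By Wagon's theorem only the construction is needed. Fix $\bar R_i$ as in Lemma \ref{walks}, and let $\eta\to0$. By Lemma \ref{gale} and compactness, we can choose $R_i\to\bar R_i$, unit vectors $e'\to e$, and numbers $\mu>0$ with $\mu\to0$, as follows. The conclusion of Lemma \ref{gale} holds for $a_i=R_ie'$ $(i<m)$ and $a_m=-R_me'$, even with $\langle x,a_i\rangle>\mu$. Moreover, Proposition \ref{cycles} applies to $b=-\mu e'$.

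If $|x|>1/2$ and $\langle x/|x|,a_i\rangle>\mu$, then the point $x$ has an edge labelled $i$. A point with $0<|x|<1-\mu$ has degree at least $m-1$, and the point $0$ has degree $1$. So no point is isolated.

Consider nonzero points of degree at most $2$ converging to a unit vector $x$ as $\eta\to0$. Either $x\in W$, or they eventually have degree $2$ and $x$ satisfies the condition for being critical with respect to their two labels. For $d\ge6$ this is clear. For $d\le5$, a pair that supplies no edge is orthogonal to $x$. If one pair supplies both hemispheres counted in Lemma \ref{gale}, then all three pairs are orthogonal to $x$.

We check Lemma \ref{match} with $L=24$. Short walks from $0$ stay near the origin, in a tree whose other points there have degree at least $5$. So they violate nothing. If any other violation occurred for arbitrarily small $\eta$, then a subsequence would converge to a linear walk. A violation of (iii) contradicts (1). A violation of (ii) contradicts (1) or (2). A violation of (i) has eleven consecutive inner points of degree $2$. In the limit at most one lies in $W$, so five consecutive ones are critical, contrary to (3). Thus Lemma \ref{match} applies for small $\eta$. \qed

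\section{The centre of the disk}\label{centre}

Put $q=13$ and $K=C_q$. Let $\eta$ generate $C_{q^2}$, and let $\cO=\zz[C_{14q^2}]\subset\cc$. For a large prime $\ell$ with $14\ell\equiv1\pmod{q^3}$, put
\[ z=\exp(2\pi i/\ell),\qquad \Gamma=C_{14\ell},\qquad G=C_{14q^2\ell}. \]
There are infinitely many such primes, by Dirichlet's theorem. The aim of this section is the following.

\begin{proposition}\label{seed}
There are an integer $E$ and a nonempty finite $C_{14}$-invariant set $\Phi$ of Laurent polynomials in $z$, both independent of $\ell$, with the following properties. The elements of $\Phi$ vanish at $z=1$ and lie in $8400\Lambda\setminus\{0\}$, where $\Lambda=\sum_{|a|\le E}\cO z^a$. Put $F=\Phi\cup\{\pm5\}$. For large $\ell$ there are $m=|\Gamma|+|G|(|\Phi|+2)$ isometries $g_i$ and a set $A_0$ such that:
\begin{enumerate}[(a)]
\item $\sum_ig_iA_0$ is a $G$-invariant set $H$, bounded independently of $\ell$, with $0\in H\subset\bigcup_{\gamma\in G}\gamma\Lambda$;
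\item if $\gamma\in\eta^j\Gamma$ and $Y=[w-\gamma]+[w+\gamma]$, then
\begin{equation}\label{domino}
\sum_ig_i\bigl([w/\gamma]+[-w/\gamma]\bigr)=\eta^{-j}\Gamma\cdot Y+G\cdot(Y*\gamma F).
\end{equation}
\end{enumerate}
\end{proposition}

We call $Y$ in (b) a \emph{domino of layer $j$}.

\subsection{Spreading a relation}

Let $Q$ be finitely supported, with values $0,\pm1$ and $Q(0)=1$. Put $Q'=Q-[0]$. A finitely supported function $t$ with values $0,\pm1$ is \emph{separated} if the points of its support have distinct nonzero moduli, at most one of which is the modulus of a point of $Q'$. For any function $t$ with such values and any $p\ne0$, the functions $T_p\gamma t$ and $T_{\gamma p}t$ are separated for all but boundedly many $\gamma$ of modulus one.

Suppose that a set $Y$ equals $\sum_it_i$ with separated $t_i$. At each point $p$, arrange the indices with $t_i(p)\ne0$ in pairs $(i,j)$ with $t_i(p)=1$ and $t_j(p)=-1$. If $p\in Y$, one positive index $i(p)$ is left over. For $|\gamma_i|=1$ we have
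\begin{equation}\label{spr}
\begin{split}
Y={}&\sum_{p\in Y}T_p\gamma_{i(p)}Q-\sum_i\sum_vQ'(v)\,T_{\gamma_iv}t_i\\
&+\sum_{(p,i,j)}\sum_vQ'(v)\bigl(T_{p+\gamma_iv}\gamma_jQ-T_{p+\gamma_jv}\gamma_iQ\bigr).
\end{split}
\end{equation}
This follows from the identities $t_i=t_i*\gamma_iQ-t_i*\gamma_iQ'$ and
\[ \gamma_iQ-\gamma_jQ=\gamma_iQ'*\gamma_jQ-\gamma_jQ'*\gamma_iQ. \]
Apart from $Y$, only the \emph{new points} $p+\gamma_iv$ and $p+\gamma_iv+\gamma_jv'$ occur in \eqref{spr}, where $v,v'$ are points of $Q'$.

\begin{lemma}\label{spread}
As functions of the $\gamma_i$, the moduli of the new points are nonconstant and pairwise different. If the new points are distinct and outside $Y$, then each occurs in exactly two terms of \eqref{spr}, with opposite signs, and each point of $Y$ occurs in exactly one term.
\end{lemma}

\begin{proof}
The second assertion is read off from \eqref{spr}. If $|p+\gamma_iv|$ and $|p'+\gamma_iv'|$ agree identically, then $v\bar p=v'\bar p'$ and $\{|p|,|v|\}=\{|p'|,|v'|\}$. As $t_i$ is separated, $p=p'$, and so $v=v'$. For two points involving $\gamma_i$ and $\gamma_j$, the coefficients of $\gamma_i$, $\gamma_j$ and $\gamma_i\bar\gamma_j$ in the squared moduli give $|p|=|p'|$, and we finish in the same way.
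\end{proof}

\subsection{A pattern}

We first work in $\cR=\cO[t_1^{\pm1},t_2^{\pm1},\dots]$, where the \emph{variables} $t_i$ are algebraically independent numbers of modulus one. Only finitely many will be used. Let $\mathfrak G$ be the group generated by $C_{14q^2}$ and the variables. Two points are \emph{equivalent} if their ratio is in $\mathfrak G$. Let $\xi=\zeta t_1$, where $\zeta$ generates $C_{14}$. Put $\theta=t_2$ and $M=\cO+\cO\theta$.

For $j$ modulo $q$, let $\Theta_j$ be the polygon $\eta^jK$, and let $\Delta_j=\Theta_j-\Theta_{j+1}$. Let $\Delta_j^\vee$ be the reflection of $\Delta_j$ in the origin. Define
\[ \Psi=\sum_j\Theta_j*\Delta_j^\vee-q^2[0],\qquad P=\Psi+\theta\Delta_0 . \]
The nonzero differences of points of $C_{q^2}$ are distinct, since $q$ is odd. Hence $P$ has values $0,\pm1$, and $P(0)=0$. Also $\Psi$ is $\eta$-invariant and $P$ is $K$-invariant.

A \emph{copy} is a function $s\cdot rT_bP$, where the coefficient $s$ is $\pm1$, the rotation $r$ is in $\mathfrak G$, and $b\in\cR$. Its \emph{losses} are the points where it is negative. The \emph{special} copy is $Q=T_{-\theta}P$.

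\begin{lemma}\label{pattern}
There are a finite set $Z\subset\cR\setminus\{0\}$ and finite families $\cT_0\ni Q$ and $\cT_1$ of copies, with sums $[0]+Z$ and $\sum_{0\le i<q^3}\xi^iZ$ respectively, such that:
\begin{enumerate}[(a)]
\item the losses of all these copies are nonzero, pairwise inequivalent, and inequivalent to the points of $Z$;
\item no two points of $Z$ have a ratio in the group generated by $C_{14}$ and the variables;
\item for the nonspecial copies $b\notin M$, and $\delta b-\delta'b'\in M$ with $\delta,\delta'\in C_{14q^2}$ only if the copies are the same and $\delta=\delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sums of copies form a $\mathfrak G$-invariant ideal $I$ of the group ring of the additive group $\cR$. Rotating $P$ by $\eta^j/\theta$ shows that the $\Delta_j$ are congruent modulo $I$. Their sum is zero, so $q\Delta_j\in I$. Hence $q\Psi\in I$ and $q(\Psi+q^2[0])\in I$. Therefore $q^3[0]\in I$.

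Furthermore, $\sum_j\Theta_j\equiv q\Theta_0-\binom q2\Delta_0$, so the polygon $C_{q^2}$ lies in $I+(q)$. Convolving three rotations of it by new variables, we get a finite \emph{set} in $I$. Let $\Pi$ be a translate of this set containing $0$.

Write $Q'=Q^+-Q^-$ with disjoint sets $Q^\pm$. The points of $Q'$ are $(\kappa-1)\theta$ with $\kappa\in K\setminus\{1\}$, the points $(\eta\kappa-1)\theta$ with $\kappa\in K$, and the points $p-\theta$ with $\Psi(p)\ne0$. Their moduli are distinct, except that $(\kappa^{\pm1}-1)\theta\in Q^+$ have the ratio $-\kappa$. With new variables $\gamma_p$, put
\[ Y_0=\sum_{p\in Q^-}T_p\gamma_p\Pi,\qquad Z=Q^++Y_0-Q^-. \]
Then $Z$ is a set satisfying (b), and $Q+Y_0=[0]+Z$. The set $Y_0$ is a sum of separated copies.

Put $Z_i=\xi^iZ$, so that $[0]+Z_i\in I$. With a new variable $\gamma$,
\[ Y_1:=\sum_{i<q^3}Z_i=\sum_{i<q^3}\bigl(Z_i*\gamma Q-\gamma Q'*([0]+Z_i)\bigr)+\gamma Q'*q^3[0]. \]
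Expanding the elements of $I$ into copies, we see that the set $Y_1$ is also a sum of separated copies. In both sums every $b$ involves a new variable, so $b\notin M$.

Apply \eqref{spr} to both sums, with further new variables $\gamma_i$. Let $\cT_0$ consist of $Q$ and the terms for $Y_0$, and let $\cT_1$ consist of the terms for $Y_1$. The losses are the points of $Q^-$ and the new points, once each. So Lemma \ref{spread} gives (a).

Modulo $M$, the values of $b$ in \eqref{spr} are $p/\gamma_i$, $b_i+\gamma_iv/r_i$ and $(p+\gamma_jv)/\gamma_i$. Here $r_i,b_i$ belong to the $i$th old copy. Compare coefficients of the $\gamma_i$. Since $b_i\notin M$, and the points $p$ of one old copy have distinct moduli, we get (c).
\end{proof}

\subsection{The isometries}

Let $g$ and $\ep$ each be $8400$ times the difference of two new variables, and put $u=1+g$. Define
\[ \Phi=\{\delta(g+\ep\kappa b):\ \delta\in C_{14},\ \kappa\in K,\ b\text{ belongs to a copy in }\cT_0\cup\cT_1\}. \]

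\emph{An infinite path.} Choose $\nu_j\in(-1)^jK$, with $\nu_0=1$, each within angle $\pi/q$ of a cube root of unity. Put $\lambda_j=\nu_0+\dots+\nu_{j-1}$ and $w_j=\lambda_j+\lambda_{j+1}$. We can always take $\nu_j$ within angle $\pi/3+\pi/q$ of $-\lambda_j$, so we can keep the $\lambda_j$ bounded. The Galois automorphism that cubes the elements of $C_{2q}$ takes every $\nu_j$ within angle $3\pi/q<\pi/4$ of $1$. So the images of the $\lambda_j$ have strictly increasing moduli, and so have the images of the $w_j$. Hence the $\lambda_j$ are pairwise inequivalent, and so are the $w_j$. Note that $\lambda_0=0$ and $w_0=1$.

Let $p$ run over representatives of the $K$-orbits in the support of $P$, with $\theta$ and $\eta\theta$ among them. Put
\[ d_{p,j}=P(p)\nu_j^{-1}(uw_j-\ep p),\qquad x_{p,j}=(-1)^j(\ep p-2u\lambda_j), \]
and let $A_1=\{d_{p,j}:j\ge0\}$. Then $u-P(p)d_{p,j}\in Kx_{p,j}$ and $u+P(p)d_{p,j}\in Kx_{p,j+1}$. Therefore, with $\Xi=\sum_p\sum_{j\ge1}K\cdot[x_{p,j}]$ and $s=\pm1$,
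\begin{equation}\label{hotel}
K\cdot T_u\{sa:a\in A_1\}=\Xi+\{\ep y:sP(y)<0\}.
\end{equation}
Changing $s$ to $-s$ adds exactly $s$ times the image of $P$ under $y\mapsto\ep y$.

\begin{lemma}\label{inequiv}
The following points are nonzero. They are pairwise inequivalent, except possibly for pairs within $\ep Z$.
\begin{enumerate}[(I)]
\item The losses and the points of $Z$, multiplied by $\ep$.
\item The points $\ep b+\kappa x_{p,j}$ with $j\ge1$.
\item The points $d_{p,j}+1+\delta(g+\ep\kappa b)$ with $\delta\in C_{14}\setminus\{1\}$.
\item The points $d_{p,j}+n$ with $n\in\{1,4,6\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write each point as $x_0+gx_1+\ep x_2$. A factor $\omega\in\mathfrak G$ between two of them cannot involve the variables of $g$ and $\ep$, so it acts on each $x_i$ separately. In (I), $x_0=x_1=0$, and in (II), $x_0=x_1\ne0$. In (III), $x_0-x_1=1-\delta$, and in (IV), $x_0-x_1=n$. So different types are inequivalent. Type (I) is covered by Lemma \ref{pattern}. In type (IV), $\omega=1$, and then $x_1$ determines $j$ and $P(p)$, and $x_2$ determines $p$. Below, primes refer to the second point, which is multiplied by $\omega$. Note that $p-p'$ is a nonzero multiple of $\theta$ only if $\{p,p'\}=\{\theta,\eta\theta\}$.

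In type (II), $x_0$ gives $j=j'$ and $\omega=\kappa/\kappa'$. Then $x_2$ gives $b-\omega b'=\pm\kappa(p'-p)\in M$. By Lemma \ref{pattern}(c), either the points coincide or both copies are special. In the latter case $p\ne p'$ would give $|1-\omega|=|1-\eta|$, which is false. So $p=p'$ and $\omega=1$.

In type (III), put $\phi=\kappa b$ and $V=P(p)\nu_j^{-1}w_j\in\zz[K]$, so that $x_0=V+1$. We have $1-\delta=\omega(1-\delta')$, and there are two cases.

Suppose that $\delta=\delta'$ and $\omega=1$. Then $V=V'$, so $j=j'$ and $P(p)=P(p')$. Now $x_2$ gives $\phi-\phi'\in M$. So $\phi=\phi'$ or both copies are special. Either way $p=p'$, since $P(\theta)\ne P(\eta\theta)$. Thus the points coincide.

Suppose that $\delta'=\delta^{-1}\ne\delta$ and $\omega=-\delta$. As $\delta\notin\mathbb Q(\eta)$, the equation $V+1=-\delta(V'+1)$ gives $V=V'=-1$. So $j=j'=0$ and $P(p)=-1$. Now $x_2$ gives $p+\phi'=-\delta(p'+\phi)$. By Lemma \ref{pattern}(c) both copies are special. Then both sides vanish, again because $\delta\notin\mathbb Q(\eta)$. So $p\in K\theta$, contrary to $P(p)=-1$.
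\end{proof}

\emph{Specialization.} Substitute $t_i=z^{L^{i-1}}$, where $L$ is large and fixed. All points of this section involve finitely many variables with bounded exponents. For such points, two lie in the same $G$-orbit after the substitution only if they were equivalent before, and nonzero points stay nonzero. Indeed, an $\cO$-linear relation among fewer than $\ell$ distinct powers of $z$ is trivial. Moreover, for large $L$ the substitution is injective on differences of exponents. The corresponding statement holds for $\Gamma$-orbits and the group in Lemma \ref{pattern}(b). Note that $\xi$ now generates $\Gamma$.

Start with the following $m$ isometries, where $s$ and $b$ belong to the same copy:
\[
\begin{array}{ll}
y\mapsto\gamma(y+1)&(\gamma\in\Gamma),\\
y\mapsto\gamma(y+4),\quad y\mapsto\gamma(y+6)&(\gamma\in G),\\
y\mapsto\gamma(y+1+\delta(g+\ep\kappa b))&(\gamma\in G,\ \delta\ne1),\\
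y\mapsto\gamma(sy+u+\ep\kappa b)&(\gamma\in G).
\end{array}
\]
They satisfy \eqref{domino}, because $-1\in\Gamma$ and $\pm\{4,6\}\cup\pm(1+\Phi)=\{\pm1\}+F$. This remains true if we replace $s$ by $-s$ in any of the isometries of the last line.

By \eqref{hotel}, the images of $A_1$ cover the $\Gamma$-orbits of the points $d_{p,j}+1$, and the $G$-orbits of all other points of Lemma \ref{inequiv} apart from $\ep Z$. Each is covered once.

For each copy $s\cdot rT_bP$ of $\cT_0$, reverse $s$ in the $q$ isometries with $\gamma=r\kappa^{-1}$. By \eqref{hotel}, this adds that copy, scaled by $\ep$, to the total coverage. For each copy of $\cT_1$, do the same with $\gamma=\xi^{1+q^3l}r\kappa^{-1}$, for all $0\le l<(|\Gamma|-1)/q^3$. These are distinct isometries, and together the changes add
\[ [0]+\Gamma\cdot\ep Z. \]
The resulting isometries are the $g_i$. Thus $\sum_ig_iA_1$ is a set containing $0$. It is $G$-invariant, except that the $G$-orbits of the points of $(A_1+1)\cup\ep Z$ are only partly covered.

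\subsection{Completing the orbits}

For each $j$ modulo $q^2$, take seven new variables $t_{j,\delta}$, indexed by $\delta\in C_7$. Construct an infinite \emph{ray} from $0$ with steps $2\gamma$, where $\gamma\in\{\eta^j\delta t_{j,\delta}\}$. Always take the step that points most nearly to the origin. For large $\ell$ the ray stays in the disk of radius $2$, so it never takes five equal steps in a row. Let $\Omega$ be the sum of the $q^2$ rays. Its points are distinct.

Take one point $x\in(A_1+1)\cup\ep Z$ from each partly covered $G$-orbit. For each $j$, split $x+\Omega$ into dominoes of layer $j$ along the translates of the $j$th ray. If $\eta^{-j}\Gamma x$ is already covered, shift the dominoes on the ray starting at $x$ by one step, so that just $x$ is omitted. Add the corresponding pairs $\pm w/\gamma$ to $A_1$, and call the result $A_0$.

By \eqref{domino}, the orbits of the points $x+\omega$ with $\omega\in\Omega$ are now completely covered. In addition we cover the orbits of $x+\omega+\gamma v$, where $v\in F$ and $\gamma$ is the direction of a domino containing $x+\omega$.

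All these points have the form $x\ne0$ plus a linear form in the new variables. So two of them are equivalent only if they have the same $x$ and are equal, and only $x$ itself is equivalent to an earlier point. The coefficients of $\omega$ are even multiples of the $\eta^j\delta$. In $\omega+\gamma v$ exactly one coefficient is not, and it identifies $\gamma$. Finally, $\omega+\gamma v=\omega'+\gamma v'$ with $v\ne v'$ would force $v-v'=\pm10$, and hence five equal steps in a row. So nothing is covered twice, and Proposition \ref{seed} is proved. \qed

\section{Tiling the rest of the disk}\label{rest}

\subsection{The tiles}

Let $\gamma_j\in\eta^jC_{14}z^{a_j}$ for $j$ modulo $q^2$, where the $a_j$ are more than $2E$ apart modulo $\ell$. The corresponding \emph{shape} is
\[ S=\Omega*\Bigl([0]+\sum_j\gamma_jF\Bigr),\qquad\text{where now }\ \Omega=\Bigl\{\sum_j\pm\gamma_j\Bigr\}. \]
It is a set of $k=2^{q^2}(1+q^2|F|)$ points. For each $j$, split $T_x\Omega$ into dominoes of direction $\gamma_j$, and add up \eqref{domino}. We see that $G\cdot T_xS$ has the form $\sum_ig_iA'$, with $A'$ a finite multiset.

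Hence Theorem \ref{t2} follows once we write $B\setminus H$, for some disk $B$ centred at $0$, as a sum of functions $G\cdot T_xS$. Indeed, adding the multisets $A'$ to $A_0$ gives $A$ with $\sum_ig_iA=B$. This equation forces $A$ to be a set and its images to be disjoint.

\begin{lemma}\label{integer}
There are an integer $e\ge1$ and an expression of $e[0]$ as a signed sum of translated shapes. Written in terms of $z$, they do not depend on $\ell$.
\end{lemma}

\begin{proof}
Treat $z$ as an indeterminate. Consider the lattice $\bigoplus_{|a|\le E'}\cO z^a$, with $E'$ large, and the shapes with all $|a_j|\le E'-E$. By the Nullstellensatz over $\mathbb Q$, it suffices to show that no homomorphism $\chi$ from the lattice to $\cc^*$ has sum zero on all these shapes. Suppose that $\chi$ does.

Call $\gamma$ regular if $\chi(\gamma)\ne\pm i$. The product of $\chi$ over a coset $C_7\gamma$ is $1$, so the coset has a regular element. If all $\gamma_j$ are regular, then the sum of $\chi$ over $\Omega$ is nonzero, and so
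\begin{equation}\label{chi}
1+\sum_j\Bigl(\chi(\gamma_j)^5+\chi(\gamma_j)^{-5}+\sum_{v\in\Phi}\chi(\gamma_jv)\Bigr)=0 .
\end{equation}
Vary one $\gamma_j$ in its $C_7$-coset. As $\Phi$ is $C_7$-invariant, $\chi^5$ takes only two values $y^{\pm1}$ on the regular elements of the coset. The product relation gives $y^{4n}=1$ for some $|n|\le7$. Here $n\ne0$, since otherwise an odd number of factors $\pm i$ would have product $1$. So $\chi(\delta z^a)^{8400}=1$ for all $\delta\in C_{14q^2}$ and $|a|\le E'-E$. If all $|a_j|\le E'-2E$, then the inner sums in \eqref{chi} equal $|\Phi|$, and the left side is positive. This is a contradiction.
\end{proof}

Let $\cS$ consist of the shapes of Lemma \ref{integer} and two more, all translated so as to contain $0$. As $\ell\to\infty$, the set $\Phi$ shrinks to $0$.
\begin{itemize}
\item For $S_0$, choose all $\gamma_j\to1$. Then $S_0$ lies within $o(1)$ of the real axis.
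\item For $S_1$, choose $\gamma_0\to1$ and all other $\gamma_j\to\exp(\pi i/3)$. Move the point $-\sum_j\gamma_j-5\gamma_0$ to $0$. Then all other points have real part at least $1-o(1)$.
\end{itemize}
Let $M$ exceed the diameters of the shapes and the moduli of the points in the relation of Lemma \ref{integer}. Let $\cD$ consist of the nonzero differences within a shape, and the nonzero points of that relation with their negatives.

Fix a large prime $n\equiv1\pmod 6$. Let $x\mapsto x^*$ be a field automorphism of $\cc$ with $\gamma^*=\gamma^n$ on $G$. The \emph{height} $|x^*|$ is $G$-invariant, and $S_1^*$ has the same limit as $S_1$.

We shall choose a small $\beta>0$, then a radius $\varrho>1/\beta$ so large that the disk $B$ of radius $\varrho$ contains $H$, and finally $\ell$. Put $N=|G|$. Implied constants are independent of $\beta,\varrho,\ell$, and $o(1)$ refers to $\ell\to\infty$. A \emph{tile} is a set $T_x\gamma S\subset B$ with $S\in\cS$ and $\gamma\in G$. Separation refers to $Q=S_1$. All choices below are made for one member of each $G$-orbit and then rotated.

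We record four facts.

\smallskip
(F1) If $x,v\ne0$, then any orbit contains $x+\gamma v$ for at most two $\gamma\in G$. This is because two circles with different centres meet in at most two points.

\smallskip
(F2) Call an invariant set $U$ \emph{$\delta$-sparse} if, for all $x\ne0$ and $v\in\cD$, at most $\delta N$ rotations give $x+\gamma v\in U$. The set $H$ is $O(1/N)$-sparse. Indeed, if some $x+\gamma v$ is in $H$, then $x$ is a combination of $O(1)$ powers of $z$. For all but $O(1)$ rotations, the exponents of $\gamma v$ are more than $2E$ away from those of $x$. Then $x+\gamma v$ lies in no rotation of $\Lambda$.

\smallskip
(F3) For $x\ne0$, let $J(x)$ be the set of $\gamma\in G$ within angle $1/(10M)$ of $-x$. If $p\in B$ is within $3M$ of $x$, $\gamma\in J(x)$ and $v\in S_1\setminus\{0\}$, then
\[ |p+\gamma v|\le\max(|p|-1/2,\ \varrho/2). \]
For a fixed proportion of $J(x)$, the rotation $\gamma^n$ is within angle $1/(10M)$ of $x^*$. For these, all points $x+\gamma v$ are higher than $x$.

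\smallskip
(F4) Each nonzero $x\in B$ has a \emph{random relation}, which writes $e[x]$ as a signed sum of $O(1)$ tiles. Starting from $x$, apply
\[ [p]=T_p\gamma S_1-\sum_{v\in S_1\setminus\{0\}}[p+\gamma v] \]
with independent uniform $\gamma\in J(p)$. After $O(1)$ rounds all remaining points $p$ are more than $M$ from the boundary. For each of them, use the relation of Lemma \ref{integer}, randomly rotated and translated to $p$. With probability $1-O(1/N)$ all tiles are separated. Every point that occurs, other than $x$, has the form
\begin{equation}\label{steps}
x+\gamma_1v_1+\dots+\gamma_hv_h\qquad(1\le h=O(1),\ v_i\in\cD),
\end{equation}
where each $\gamma_i$, given the earlier ones, takes any value with probability $O(1/N)$. So all these points avoid a given $o(1)$-sparse set with probability $1-o(1)$.

\subsection{A reservoir and its absorbers}

Let $\delta=N^{-\kappa}$, with a small constant $\kappa>0$. Put each orbit of $B\setminus H$ into a set $R$ independently with probability $\delta$. Call $T_x\gamma S_1$ a \emph{reserve tile} of $x$ if $\gamma\in J(x)$, the tile is separated, and its other points lie in $R$ and are higher than $x$. We can arrange that:
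\begin{itemize}
\item $R$ is $2\delta$-sparse;
\item every $x\in B\setminus H$ has at least $c\delta^{k-1}N$ reserve tiles, with $c>0$ fixed;
\item every $p\in R$ lies in $O(\delta^{k-1}N)$ rotated translates of $S_1$ contained in $R$.
\end{itemize}
The expectations are right by (F2) and (F3). By (F1), each count depends on $O(N)$ orbits and changes by $O(1)$ with any one of them, and each orbit affects $O(N)$ counts. So McDiarmid's inequality and the local lemma apply.

Let each $x\in R$ choose a random reserve tile $t(x)\subset R$. The expected number of these through a given point is $O(1)$. By Chernoff's inequality and the local lemma, we can make every point lie in at most $\log^2N$ of them.

We shall twice use the following selection principle. Suppose that each of a family of \emph{tasks} has a random \emph{candidate}. This is a set of at most $C$ orbits, containing any given orbit with probability $O(1/N)$. Each task can meet $N^{O(1)}$ orbits, and each orbit can be met by $N^{O(1)}$ tasks. The \emph{load} of an orbit is the expected number of candidates containing it. \emph{If all loads are at most $N^{-a}$, with $0<a\le1/2$, then there are pairwise disjoint candidates whose union is $O(N^{-a/(2C)})$-sparse.}

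To prove this, choose a random host set of orbits with density $N^{-a/(2C)}$. By McDiarmid's inequality and the local lemma, we may assume that the host is as sparse as claimed, and that each candidate lies in it with probability at least $N^{-a/2}/2$. Condition each candidate on lying in the host. The loads are now $o(1)$. Apply the local lemma to the events that the candidates of two tasks meet.

In our applications the candidate points have the form \eqref{steps}. Their roots $x$ lie in an $N^{-a'}$-sparse set, with $a'>0$ fixed, and each root serves $(\log N)^{O(1)}$ tasks. Reading \eqref{steps} backwards from a given point, we see that the loads are at most $N^{-a'}(\log N)^{O(1)}$. We always condition on avoiding $H$ and the orbits used earlier, and on the required separation and distinctness of orbits. These events have probability $1-o(1)$.

First give each $p\in R$ exactly $e\lceil\log^2N\rceil$ \emph{tails}. A tail is a set $T_p\gamma S_1-[p]$, where $\gamma\in J(p)$ and $T_p\gamma S_1$ is separated. By the selection principle, all tails can be taken in disjoint new orbits.

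Next consider every set $Y$ of one of two kinds:
\begin{enumerate}[(a)]
\item the union of $e$ tails of one point $p\in R$;
\item the union of one tail from each point of some $t(x)$.
\end{enumerate}
Each $Y$ is a signed sum of $O(1)$ separated tiles. Namely, complete its tails to tiles, and subtract a random relation for $e[p]$ in case (a), or $t(x)$ in case (b). Apply \eqref{spr} with $Q=S_1$, taking $\gamma_i$ uniformly from $J(p_i)$, where $p_i$ is a point of the $i$th tile. By (F3), all terms lie in $B$. By Lemma \ref{spread}, the new points have distinct moduli with probability $1-O(1/N)$. They form a set $W_Y$, which is partitioned by the negative terms, while $W_Y\cup Y$ is partitioned by the positive terms. By the selection principle, all $W_Y$ can be taken in disjoint new orbits.

Let $U'$ be the union of the orbits of all tails and all $W_Y$. Then $R\cup U'$ is $o(1)$-sparse.

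\begin{lemma}\label{absorb}
For every invariant $R'\subset R$, the set $R'\cup U'$ is a sum of functions $G\cdot t$, where the $t$ are tiles.
\end{lemma}

\begin{proof}
There are invariant numbers $c_x\in\{0,\dots,e-1\}$, for $x\in R$, such that
\[ R'(p)+\sum_{x:\,p\in t(x)}c_x\equiv0\pmod e\qquad\text{for all }p\in R. \]
Indeed, the congruence for $p$ involves $c_p$ and otherwise only lower points. So any finitely many of the congruences form a triangular system, and compactness applies.

Cover each $p\in R'$ together with one of its tails. For each $x$, form $c_x$ sets of kind (b), always using fresh tails; there are enough of them. The number of tails left at each point is divisible by $e$, so they can be grouped into sets of kind (a). Tile $W_Y\cup Y$ for the sets $Y$ so formed, and $W_Y$ alone for all others.
\end{proof}

\subsection{A fractional tiling}

Put $V=B\setminus(H\cup R\cup U')$. Call a tile \emph{good} if it is separated and lies in $V$. Weights are attached to the triples $(x,\gamma,S)$. The \emph{degree} of a point is the total weight of the tiles containing it.

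\begin{lemma}\label{frac}
The good tiles have invariant nonnegative weights, of size $O(1/(\beta N))$, such that every point of $V$ has degree $1$.
\end{lemma}

\begin{proof}
Let $\psi(r)$ be $1$ for $r\le\varrho/4$, be $1/2$ for $r\ge\varrho/2$, and be linear in between. Give every tile $T_x\gamma S$ the weight $\psi(|x|)/(k|\cS|N)$. The degree of $y$ is then $1-f(|y|)+O(1/\varrho)+o(1)$. Here $1-f(r)$ is $\psi(r)$ times the probability that a random shape, placed with a random one of its points at $r$ and rotated by a uniform angle, lies in $B$. Thus $0\le f\le1$, and $f(r)=0$ for $r\le\varrho/4$.

If $r,r'\le\varrho-\sqrt\beta/2$ and $|r-r'|=O(\beta)$, then $f(r)-f(r')=O(\beta^{1/4})$. Indeed, a difference $v$ with $|v|<\sqrt\beta/4$ never leads out of $B$ from these points. For a longer $v$, the cosine of the angle at which it reaches the boundary changes by $O(\sqrt\beta)$.

Now use $S_0$ tangentially. If $|x|\le\varrho-\sqrt\beta$ and $\gamma$ is within angle $\beta$ of $ix$, add $\pi f(|x|)/(k\beta N)$ to the weight of $T_x\gamma S_0$. When $f(|x|)\ne0$, the points of this set have modulus $|x|+O(\beta)$, so it is a tile. For given $y$ and $v\in S_0$, the rotations that satisfy the angle condition with $x=y-\gamma v$ fill an arc of length $2\beta(1+O(1/\varrho))$. Hence all degrees are at most $1+O(\beta^{1/4})$, and they equal $1+O(\beta^{1/4})$ outside the ring $|y|>\varrho-2\sqrt\beta$.

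Delete the tiles that are not good. By sparseness, the degrees in $V$ change by $o(1)$.

If $y\in V$ lies in the ring and has degree below $1$, spread its deficit evenly over the good tiles $T_y\gamma S_1$ with $\gamma\in J(y)$. Any other point gains $O(\beta^{1/4})$ from this. The reason is that a circle of radius between $1/2$ and $M$ has only a proportion $O(\beta^{1/4})$ in the ring. Now all degrees in $V$ are $1+O(\beta^{1/4})$.

Finally, for each $y\in V$, add $(1-\deg y)/e$ times the expectation of its random relation, conditioned on all its tiles being good. This makes all degrees exactly $1$. Fix a tile and a position in the relation. The tile and the $h$ rotations leading to it determine $y$, and each such choice has probability $O(N^{-h-1})$. So each weight changes by $O(\beta^{1/4}/N)$. Every good tile had weight at least $1/(2k|\cS|N)$, so the weights stay nonnegative if $\beta$ is small.
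\end{proof}

\subsection{Proof of Theorem \ref{t2}}

We use the ``nibble with reserves'' theorem of Delcourt and Postle \cite{DP1}, as stated in \cite[Theorem 2.8]{DP2}, with the exponent there equal to $1/3$.

\begin{theorem}[Delcourt--Postle]\label{nibble}
For every $k\ge2$ there is $\alpha>0$ such that the following holds for large $D$. Let a finite $k$-uniform multi-hypergraph with codegrees at most $D^{2/3}$ be the edge-disjoint union of $\mathcal H_1$ and $\mathcal H_2$, whose vertex sets meet in $X$. Suppose that:
\begin{enumerate}[(i)]
\item in $\mathcal H_1$, all degrees are at most $D$, and those in $X$ are at least $D-D^{2/3}$;
\item every edge of $\mathcal H_2$ has exactly one vertex in $X$;
\item in $\mathcal H_2$, the degrees in $X$ are at least $D^{1-\alpha}$, and the others are at most $D$.
\end{enumerate}
Then some matching covers $X$.
\end{theorem}

Let the vertices be the orbits in $V\cup R$, and put $D=N^2$. Each orbit of good tiles of weight $w$ gives $\lfloor Dw\rfloor$ parallel edges of $\mathcal H_1$. Each orbit of reserve tiles of points of $V$ gives $\lfloor N/k\rfloor$ parallel edges of $\mathcal H_2$.

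The degrees in $\mathcal H_1$ lie between $D-O(N)$ and $D$. By (F1), the codegrees are $O(N/\beta)$. In $\mathcal H_2$, the orbits of $R$ have degree at most $D$. Those of $V$ have degree at least a constant times $\delta^{k-1}D$, which exceeds $D^{1-\alpha}$ if $\kappa\le\alpha/k$.

So Theorem \ref{nibble} applies to any finite set $X$ of orbits of $V$ and the edges meeting it. Our hypergraph is locally finite, so by compactness one matching covers all of $V$. It leaves an invariant set $R'\subset R$ uncovered, and Lemma \ref{absorb} tiles $R'\cup U'$.

Thus $B\setminus H$ is a sum of functions $G\cdot T_xS$, as required. Hence the disk is $m$-divisible for
\[ m=14\ell\bigl(1+q^2(|\Phi|+2)\bigr) \]
and all large primes $\ell$ with $14\ell\equiv1\pmod{q^3}$. \qed

\section{Problems and results in dimension $d$}\label{prob}

For $d\ge5$ the problem is completely solved. In lower dimensions we have $4\le\tau(B_3)\le6$ and $5\le\tau(B_4)\le6$. We do not know whether $B_3$ is $4$- or $5$-divisible, or whether $B_4$ is $5$-divisible. Our method needs almost all of the sphere to be covered three times by $m$ hemispheres, and this requires $m\ge6$.

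The number of pieces in Theorem \ref{t2} is enormous. We have not determined $\tau(B_2)$, nor whether the disk is $m$-divisible for all large $m$. The disk is not $2$-divisible, and \cite{KS} reports an unpublished proof that it is not $3$-divisible.

We claim no regularity for the pieces. In particular, Theorem \ref{t2} does not answer Stein's question \cite[C6]{CFG}, whether a disk can be dissected into congruent pieces so that the centre is interior to one of them. Can the disk be partitioned into finitely many congruent measurable sets?

\end{document}
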